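\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\diag}{diag}

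\title{The decay law of optical solitons under white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fate of a pulse governed by the focusing cubic Schr\"odinger equation on the line when the dispersion coefficient is perturbed by a white noise of small variance $\eps$. Over distances $t/\eps$, with $t$ arbitrarily large, a soliton of initial amplitude $A$ keeps its shape and its amplitude converges to $A(1+\frac{32}{15}A^4t)^{-1/4}$. This proves a law predicted in the physics literature. The result holds for generic initial data of any size and with any number of solitons, and it gives the spectrum of the emitted radiation explicitly. The radiation is not assumed small, and it eventually carries almost all the mass.
\end{abstract}

\section{Introduction}

The purpose of this article is to describe, as $\eps\to0$, the solution of the highly-oscillatory nonlinear Schr\"odinger equation (NLS) with white noise dispersion
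\begin{equation}\label{eq:main}
du=\frac{i}{\eps}\big(\partial_x^2u+2|u|^2u\big)\,dt+i\,\partial_x^2u\circ dW(t),\qquad x\in\R,\quad u(0)=u_0,
\end{equation}
where $W$ is a real Brownian motion and the product is in the Stratonovich sense. In the variable $z=t/\eps$, and with another Brownian motion $\widetilde W$, the equation reads
$$i\partial_zu+\Big(1+\sqrt\eps\,\frac{d\widetilde W}{dz}\Big)\partial_x^2u+2|u|^2u=0 .$$
It models an optical fiber whose dispersion fluctuates around an anomalous mean value, $z$ being the distance along the fiber. A perfect fiber transmits the solitons $A\sech(Ax)e^{iA^2z}$ without distortion. In a random fiber they radiate and broaden. We prove that their amplitude follows the deterministic law
\begin{equation}\label{eq:law}
A(t)=A(0)\Big(1+\frac{32}{15}A(0)^4\,t\Big)^{-1/4}
\end{equation}
on every bounded interval of $t$. More generally, a generic pulse splits into solitons and radiation, and each soliton obeys \eqref{eq:law}.

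White noise dispersion was derived as a limit of random dispersion in \cite{Marty,dBD10}, and the Cauchy problem is studied in \cite{dBD10,DT,CG,Robert}. Many integrators have been designed for it, see \cite{Marty,BdBD,CD,LV}. Laurent and Vilmart \cite{LV}, whose work is our starting point, treat a highly-oscillatory regime with zero mean dispersion, and name the behavior of pulses in random fibers as the aim of such computations. Their limit model is obtained in finite dimension by averaging over a linear periodic flow. To describe solitons, one has to keep the mean dispersion and average over the NLS flow itself, which is nonlinear and is not recurrent on the line.

The law \eqref{eq:law} was obtained by formal perturbation theory, and tested numerically, by Chertkov, Chung, Dyachenko, Gabitov, Kolokolov and Lebedev \cite{Chertkov}. We refer to \cite{KM,KN} for soliton perturbation theory and to the review \cite{AG} for related predictions. Garnier \cite{Garnier} derived effective equations for solitons in random media under an adiabatic hypothesis on the radiation. Rigorous modulation theories for stochastic solitons, such as \cite{dBD07,dBF}, apply as long as the remainder is small in the energy space, and the averaging theorem of \cite{KP} concerns a damped equation on the circle. We know of no previous proof of \eqref{eq:law}.

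There are two difficulties. First, the mass lost by the soliton stays in the solution, so the remainder is not small in $L^2$. Its weighted norms are not bounded uniformly in $\eps$, which rules out the known results on soliton resolution \cite{BJM}. Second, part of the radiation is emitted at the velocity of the soliton. It could gather into small new solitons, which the noise could then amplify.

We answer the first difficulty with a virial estimate: on average in time, and uniformly on bounded sets of $H^1$, a solution of the NLS is controlled locally by the sum of the cubes of its soliton amplitudes. For the second, we compare the scattering coefficient of the solution with its predicted value in a weighted Bergman norm. This norm controls the new solitons, and its growth is controlled by the local size of the radiation. The exponents in the three estimates match, so that the Gronwall lemma applies.

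In Section \ref{sec:model} we present the limit model. Section \ref{sec:analysis} contains the deterministic estimates. The convergence theorem is stated and proved in Section \ref{sec:convergence}, and Section \ref{sec:application} gives its consequences for the peak amplitude and the spectrum of the signal.

\section{A limit model for pulses in random fibers}\label{sec:model}

Let $\Phi_z$ be the flow of the deterministic equation $i\partial_zu+\partial_x^2u+2|u|^2u=0$. It preserves the Schwartz class, and conserves the mass and the energy
$$M(u)=\int|u|^2dx,\qquad E(u)=\int\big(|\partial_xu|^2-|u|^4\big)dx .$$
For $\lambda=\xi+i\eta$ in the upper half-plane $\C_+$, a \emph{soliton with eigenvalue $\lambda$ and center $x_0$} is a function
$$Q(x)=2\eta\sech\big(2\eta(x-x_0)\big)\,e^{i\gamma-2i\xi(x-x_0)},\qquad \gamma\in\R .$$
Its amplitude is $A=2\eta$ and its velocity is $-4\xi$.

For an integrable off-diagonal $2\times2$ matrix function $U$ and for $\Imag k\ge0$, we set $\Lambda=\diag(0,2ik)$ and denote by $\TT(x,y)$, $x\ge y$, the propagator of $\partial_x=\Lambda+U(x)$. We define a column vector, a row vector and a number independent of $x$ by
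$$r(x)=\lim_{y\to-\infty}\TT(x,y)e_1,\qquad l(x)=\lim_{y\to+\infty}e_1^T\TT(y,x),\qquad a=l(x)r(x).$$
The dependence on $U$ is shown by square brackets when needed. For a scalar function $u$ we put
$$U_u=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad a(u)=a(\,\cdot\,;u)=a[U_u].$$

We use the following classical facts for Schwartz functions \cite{ZS,FT}. The function $a(u)$ is holomorphic in $\C_+$, continuous up to $\R$, and conserved by $\Phi_z$. Along the flow, $e^{-i(kx+2k^2z)}r$ and $e^{i(kx+2k^2z)}(-l_2,l_1)^T$ solve the Lax pair
\begin{equation}\label{eq:lax}
\partial_x\psi=(-ik\sigma+U_u)\psi,\qquad \partial_z\psi=\big(-2ik^2\sigma+2kU_u+i\sigma(\partial_xU_u-U_u^2)\big)\psi,
\end{equation}
where $\sigma=\diag(1,-1)$. On the real line, $|a|^2+|b|^2=1$, where $b=\lim_{x\to\infty}e^{-2ikx}r_2(x)$ is a Schwartz function of $k$. As $k\to\infty$,
\begin{equation}\label{eq:expansion}
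\log a(k;u)=\frac{M(u)}{2ik}+\frac{c_2(u)}{k^2}+\frac{E(u)}{8ik^3}+O(k^{-4}).
\end{equation}
If $a(u)$ has no real zero, or if $u$ has compact support, then $a(u)$ has finitely many zeros $\nu\in\C_+$ and
\begin{equation}\label{eq:factor}
a(k;u)=\prod_\nu B_\nu(k)\,\exp\Big(\frac1{2\pi i}\int_\R\frac{\log|a(s;u)|^2}{s-k}\,ds\Big),\qquad B_\nu(k)=\frac{k-\nu}{k-\bar\nu}.
\end{equation}
Zeros are always counted with multiplicity. For a soliton, $a(Q)=B_\lambda$.

\begin{ass}\label{ass}
The initial condition $u_0$ is a Schwartz function, $a(u_0)$ does not vanish on $\R$, and its zeros $\xi_j+i\eta_j(0)$, $j=1,\dots,N$, are simple and have distinct real parts.
\end{ass}

This is the usual genericity condition of inverse scattering theory, see \cite{BC}. It involves no smallness, and it holds for a soliton. The limit model consists of the eigenvalues $\lambda_j(t)=\xi_j+i\eta_j(t)$ and of a spectral density of radiation $n_t$, which solve
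\begin{equation}\label{eq:model}
\frac{d\eta_j}{dt}=-\frac{128}{15}\eta_j^5,\qquad \partial_tn_t(s)=\sum_{j=1}^N\beta_{\lambda_j(t)}(s)^2,\qquad n_0(s)=-\log|a(s;u_0)|^2,
\end{equation}
with
$$\beta_\lambda(s)=2\pi|s-\lambda|^2\sech\frac{\pi(s-\xi)}{2\eta}.$$
Thus $A_j=2\eta_j$ is given by \eqref{eq:law}. The corresponding scattering coefficient is
$$a_t^*(k)=\prod_{j=1}^NB_{\lambda_j(t)}(k)\,\exp\Big(-\frac1{2\pi i}\int_\R\frac{n_t(s)}{s-k}\,ds\Big).$$
It satisfies $a_0^*=a(u_0)$ and
\begin{equation}\label{eq:Gamma}
\partial_ta_t^*=a_t^*\sum_{j=1}^N\Gamma_{\lambda_j(t)},\qquad
\Gamma_\lambda(k)=\frac{128}{15}\,i\eta^5\Big(\frac1{k-\lambda}+\frac1{k-\bar\lambda}\Big)-\frac1{2\pi i}\int_\R\frac{\beta_\lambda(s)^2}{s-k}\,ds .
\end{equation}
Since $n_t$ and $\beta_\lambda$ are Schwartz functions, $a_t^*-1$ and $\partial_ta_t^*$ are $O((1+|k|)^{-1})$ on $\C_+$, and $|a_t^*|$ is bounded below away from the points $\lambda_j(t)$. Both properties are uniform for bounded $t$.

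\section{Analysis of the deterministic flow}\label{sec:analysis}

We fix $u_0$ satisfying Assumption \ref{ass} and a final time $T>0$. From now on $t\in[0,T]$. Let $\BB_R$ be the set of Schwartz functions with $M(u)\le M(u_0)$ and $\|u\|_{H^1}\le R$. By conservation of mass and energy, $\Phi_z\BB_R\subset\BB_{R'}$ with $R'$ independent of $z$. Positive constants $C,c$ may depend on $u_0$, $T$ and $R$, and any other dependence is indicated.

\subsection{Regularity of the scattering data}

Let $H=M(u_0)+1$ and $\Sigma=\{0<\Imag k<H\}$. For a function $f$ of $k$ we define
$$|f|_\infty=\sup_{\Imag k\ge0}|f(k)|,\qquad |f|_2=\sup_{\delta\ge0}\|f(\cdot+i\delta)\|_{L^2(\R)},\qquad \|f\|_\Sigma^4=\int_\Sigma|f(k)|^4\Imag k\,d^2k,$$
so that $\|f\|_\Sigma^4\le C|f|_\infty^2|f|_2^2$. The two quantities that drive the proof are
$$\Delta_t(u)=\|a(u)-a_t^*\|_\Sigma,\qquad S(u)=\sum_{\nu\in\C_+,\ a(\nu;u)=0}(\Imag\nu)^3 .$$

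\begin{lemma}\label{lem:basic}
Consider potentials $U=U_v+P$, with $v\in L^1\cap L^2$, $P$ off-diagonal and $\|v\|_{L^2}+\|P\|_{L^1}+\|P\|_{L^2}\le C$. The following estimates hold, with constants independent of $\|v\|_{L^1}$.
\begin{enumerate}
\item $|\TT(x,y)|_\infty\le e^{\|P\|_{L^1}}$. If $P=0$, then $|\TT(x,y)-e^{(x-y)\Lambda}|_2\le C\|v\|_{L^2(y,x)}$.
\item $|r(x)-e_1|_2\le C(\|v\|_{L^2(-\infty,x)}+\|P\|_{L^2(-\infty,x)})$, and symmetrically for $l(x)-e_1^T$.
\item For two such potentials, $|a[U]-a[U']|_\infty+|a[U]-a[U']|_2\le C\|U-U'\|_{L^1}$.
\item For $\Imag k\ge\delta>0$, the map $u\mapsto a(k;u)$ extends to a smooth function on $L^2$ whose derivatives are bounded on bounded sets, uniformly in $k$. On $\BB_R$, we have $|a(k;u)-1|\le C_\delta/|k|$.
\item For a Schwartz function $u$, the zeros of $a(u)$ satisfy $4\sum\Imag\nu\le M(u)$. If $u\in C_c^\infty$, then $E(u)\ge-\frac{16}3S(u)$.
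\end{enumerate}
\end{lemma}

The proof is given in the appendix. The next lemma explains the choice of the norm.

\begin{lemma}\label{lem:zeros}
Let $u\in\BB_R$, and assume that $\Delta=\Delta_t(u)$ is small enough. Then $a(u)$ has simple zeros $\mu_1,\dots,\mu_N$ with $|\mu_j-\lambda_j(t)|\le C\Delta$ and $|\partial_ka(\mu_j;u)|\ge c$, and its other zeros satisfy $\sum(\Imag\nu)^3\le C\Delta^4$.
\end{lemma}

\begin{proof}
Put $f=a(u)-a_t^*$. For $0<\Imag k\le H/2$, subharmonicity gives
\begin{equation}\label{eq:mean}
|f(k)|^4(\Imag k)^3\le C\int_{|k'-k|<\frac12\Imag k}|f(k')|^4\Imag k'\,d^2k'\le C\Delta^4 .
\end{equation}
Outside discs of small fixed radius around the $\lambda_j(t)$, we have $|a_t^*|\ge2c_0$ for some $c_0>0$. The theorem of Rouch\'e and the Cauchy estimates provide exactly one zero $\mu_j$ in each disc, with the stated bounds. By Lemma \ref{lem:basic}(5), the other zeros belong to
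$$\Omega=\{0<\Imag k\le H/2,\ |f(k)|\ge c_0\}.$$
By \eqref{eq:mean}, this set lies below the height $C\Delta^{4/3}$, hence far below the discs.

Call a dyadic interval $I\subset\R$ bad if $I\times(|I|/2,|I|]$ meets $\Omega$. The boxes $I\times(0,|I|]$ over the maximal bad intervals cover $\Omega$. For such an interval, let $k_I$ be the point at height $2|I|$ above its midpoint. The parent of $I$ is not bad, so $|a(k_I;u)|\ge c_0$. Since $|a(u)|\le1$, we have $|a(u)|\le\prod_\nu|B_\nu|$. For $\nu$ in the box,
$$-\log|B_\nu(k_I)|\ge\frac{1-|B_\nu(k_I)|^2}{2}=\frac{2\Imag k_I\Imag\nu}{|k_I-\bar\nu|^2}\ge c\,\frac{\Imag\nu}{|I|}.$$
The zeros in the box therefore satisfy $\sum\Imag\nu\le C|I|$, and so $\sum(\Imag\nu)^3\le C|I|^3$. We bound $|I|^3$ by the first inequality of \eqref{eq:mean} at a point of $\Omega\cap(I\times(|I|/2,|I|])$. The discs obtained for distinct dyadic intervals have bounded overlap, and summing over $I$ ends the proof.
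\end{proof}

\subsection{Emission by separated solitons}

For a functional $I$ we introduce the derivatives along the linear and the nonlinear parts of the flow,
$$\DD I(u)=\frac{d}{dy}\Big|_{y=0}I\big(e^{iy\partial_x^2}u\big),\qquad \NN I(u)=\frac{d}{d\theta}\Big|_{\theta=0}I\big(e^{2i\theta|u|^2}u\big).$$
We shall see in Section \ref{sec:convergence} that, up to small errors, $a(u(t))$ has drift $\frac12\NN^2a$ and diffusion coefficient $-\NN a$. For complex $|\theta|\le1$, let $U_u^\theta$ be the off-diagonal matrix with entries $ue^{2i\theta|u|^2}$ and $-\bar ue^{-2i\theta|u|^2}$. Then $a[U_u^\theta]$ is holomorphic in $\theta$, and its derivatives at $0$ are the $\NN^na(u)$. On $\BB_R$ we have $|U_u^\theta-U_u|\le C|u|^3$, so Lemma \ref{lem:basic}(3) and the Cauchy formula give
\begin{equation}\label{eq:bounded}
\|\NN a(u)\|_\Sigma+\|\NN^2a(u)\|_\Sigma\le C,\qquad u\in\BB_R .
\end{equation}

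\begin{lemma}\label{lem:soliton}
A soliton $Q$ with eigenvalue $\lambda$ satisfies $\NN a(Q)=0$ and $\frac12\NN^2a(Q)=B_\lambda\Gamma_\lambda$.
\end{lemma}

\begin{proof}
The function $a$ is invariant under translations and constant phases. Moreover $a(k;e^{-2i\xi x}u)=a(k-\xi;u)$ and $a(k;Au(A\,\cdot))=a(k/A;u)$, and this scaling multiplies $\theta$ by $A^2$. We may thus take $Q=\sech x$ and $\lambda=i/2$. With $p=2k$, one checks that
$$r(x)=\frac1{p+i}\big(p-i\tanh x,\ -i\sech x\big)^T .$$
Let $Q^\theta=e^{2i\theta Q^2}Q$ for real $\theta$. Its coefficient $b$ vanishes at $\theta=0$. By Lemma \ref{lem:basic}(1)--(2) and holomorphy in $\theta$, we have $b=\theta b_1+O(\theta^2)$ in $L^2(\R)\cap L^\infty(\R)$. With $h=2i\sech^3x$, the variation of constants formula gives
\begin{align*}
|b_1(k)|&=\Big|\int(hr_2^2+\bar hr_1^2)e^{-ipx}dx\Big|\\
&=\frac2{1+p^2}\Big|\int\sech^3x\,\big(p^2-1-2ip\tanh x+2\sech^2x\big)e^{-ipx}dx\Big|.
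\end{align*}
The Fourier transform of $\sech^3$ is $g(p)=\frac\pi2(1+p^2)\sech\frac{\pi p}2$. Those of $\sech^3\tanh$ and $\sech^5$ are $-\frac{ip}3g$ and $\frac{9+p^2}{12}g$. Hence $|b_1(k)|=g(2k)=\beta_{i/2}(k)$, and
$$\log|a(s;Q^\theta)|^2=-\theta^2\beta_{i/2}(s)^2+O(\theta^3)\ \text{ in }L^1(\R),\qquad \frac1\pi\int\beta_{i/2}^2\,ds=\int\sech^6x\,dx=\frac{16}{15}.$$
For small $\theta$, Lemma \ref{lem:basic}(3) shows that $a(Q^\theta)$ has no real zero and exactly one zero in $\C_+$. As $Q^\theta$ is even, $a(-\bar k)=\overline{a(k)}$, so this zero has the form $i\eta(\theta)$. Comparing \eqref{eq:expansion} with \eqref{eq:factor}, we find
$$2=M(Q^\theta)=4\eta(\theta)-\frac1\pi\int\log|a(s;Q^\theta)|^2ds,$$
that is, $\eta(\theta)=\frac12-\frac4{15}\theta^2+O(\theta^3)$. Inserting both expansions in \eqref{eq:factor} gives $a(Q^\theta)=B_{i/2}+\theta^2B_{i/2}\Gamma_{i/2}+O(\theta^3)$.
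\end{proof}

We now show that this computation survives the presence of radiation of large mass, up to the real axis.

\begin{proposition}\label{prop:emission}
Let $L\ge1$ and $u=\sum_jQ_j+v\in\BB_R$, where the $Q_j$ are solitons with eigenvalues $\lambda_j(t)$ and centers $x_j$ at mutual distances at least $2L$. Set
$$\EE^4=\|v\|_{L^\infty}^4+\sum_{j=1}^N\int_{|x-x_j|\le L}|v|^4dx+\frac1L .$$
Then $\|a(u)-a(v)\prod_jB_{\lambda_j(t)}\|_\Sigma\le C\EE$ and
$$\|\NN a(u)\|_\Sigma+\big\|\tfrac12\NN^2a(u)-\partial_ta_t^*\big\|_\Sigma\le C\big(\EE+\Delta_t(u)\big).$$
\end{proposition}

\begin{proof}
In this proof, $O(\EE)$ refers to the norm $\|\cdot\|_\Sigma$. Fix $|\theta|\le1$ and put $P_j=U_{Q_j}^\theta$, so that $|P_j(x)|\le Ce^{-c|x-x_j|}$. Let $P$ be one of the $P_j$, with center at $0$ after a translation, and let $V$ be the sum of $U_v$ and of some of the other $P_j$. We first prove
\begin{equation}\label{eq:product}
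a[V+P]=a[V]\,a[P]+O(\EE).
\end{equation}

\emph{Step 1: $r_2[V](x)=O(\EE)$ for $-L/2\le x\le0$.} Let $g(x)=\TT[U_v](x,-L)\,r[V](-L)$. By the Duhamel formula, $|r[V](x)-g(x)|_\infty\le Ce^{-cL}$. The second components of both vectors are bounded in $|\cdot|_2$, so it is enough to estimate $g_2(x)$. On the line $\Imag k=\delta$, put
$$m(\delta)=\int_{-L}^xe^{-\delta(x-y)}|v(y)|^2dy\le C .$$
The equation $\partial_xg_2=2ikg_2-\bar vg_1$ gives $|g_2(x)|^2\le C(e^{-2\delta L}+m(\delta)/\delta)$. For the $L^2$ norm on the same line, Lemma \ref{lem:basic}(1) gives
$$\|g_2(y)\|_{L^2}\le e^{-2\delta h}\|g_2(y-h)\|_{L^2}+C\|v\|_{L^2(y-h,y)} .$$
We iterate from $x$ down to $-L$ with steps $h=1/\delta$, the last one being shorter, and obtain $\|g_2(x)\|_{L^2}^2\le C(e^{-2\delta L}+m(\delta))$. Multiplying the two bounds yields
$$\|g_2(x)\|_\Sigma^4\le C\int_0^H\big(e^{-2\delta L}+m(\delta)^2\big)d\delta\le\frac CL+C\int_{-L}^x\int_{-L}^x\frac{|v(y)|^2|v(y')|^2}{(x-y)+(x-y')}\,dy\,dy' .$$
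By Hilbert's inequality, the double integral is at most $\pi\int_{-L}^x|v|^4$.

\emph{Step 2: proof of \eqref{eq:product}.} Put $\alpha^-=r_1[V](0)$ and $\tilde r=r[V]+\alpha^-(r[P]-e_1)$. This vector tends to $e_1$ at $-\infty$ and satisfies
$$\partial_x\tilde r-(\Lambda+V+P)\tilde r=-P\,(r[V]-\alpha^-e_1)-\alpha^-V\,(r[P]-e_1).$$
The propagators are bounded, so
$$\big|r[V+P](0)-\alpha^-r[P](0)\big|\le|r_2[V](0)|+C\int_{-\infty}^0\Big(|P|\,\big|r[V]-\alpha^-e_1\big|+|V|\,\big|r[P]-e_1\big|\Big)dx .$$
For $x\le0$, Lemma \ref{lem:basic}(2) gives $\|r[P](x)-e_1\|_\Sigma\le Ce^{-c|x|}$ and $\|r_2[V](x)\|_\Sigma\le C$. The equation for $r_1$ then gives $\|r_1[V](x)-\alpha^-\|_\Sigma\le C\int_x^0|V|$. Also $\int e^{-c|x|}|V|\,dx\le C\EE$. With Step 1, we conclude that
$$r[V+P](0)=\alpha^-r[P](0)+O(\EE).$$
Symmetrically, with $\alpha^+=l_1[V](0)$, we have $l[V+P](0)=\alpha^+l[P](0)+O(\EE)$. Since $a=l(0)r(0)$ and $a[V]=\alpha^+\alpha^-+O(\EE)$, this proves \eqref{eq:product}.

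\emph{Step 3: differentiation in $\theta$.} We have the pointwise bound
$$\Big|U_u^\theta-U_v-\sum_jP_j\Big|\le C\Big(|v|^3+|v|\sum_j|Q_j|^2+\sum_{j\ne j'}|Q_jQ_{j'}|\Big),$$
and the right-hand side has an $L^1$ norm at most $C\EE$. Lemma \ref{lem:basic}(3) and $N$ applications of \eqref{eq:product} give
$$a[U_u^\theta]=a(v)\prod_ja[U_{Q_j}^\theta]+O(\EE),$$
uniformly in $|\theta|\le1$. Write $B=\prod_jB_{\lambda_j(t)}$ and $\Gamma=\sum_j\Gamma_{\lambda_j(t)}$. By the Cauchy formula and Lemma \ref{lem:soliton},
$$a(u)=a(v)B+O(\EE),\qquad \NN a(u)=O(\EE),\qquad \tfrac12\NN^2a(u)=a(v)B\Gamma+O(\EE).$$
The function $f=a(v)B-a_t^*$ satisfies $\|f\|_\Sigma\le C\EE+\Delta_t(u)$ and vanishes at the simple poles $\lambda_j(t)$ of $\Gamma$. Away from these poles $\Gamma$ is bounded. Near them we use the maximum principle for $\Gamma f$ and the mean value inequality for $f$. This gives $\|\Gamma f\|_\Sigma\le C\|f\|_\Sigma$, and we conclude with \eqref{eq:Gamma}.
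\end{proof}

\subsection{Dispersion of the radiation}

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. We first check that cutting a function where it is small creates no solitons.

\begin{lemma}\label{lem:cut}
For every $\kappa>0$ there are $h_\kappa$ and $C_\kappa$ such that, for $w\in\BB_R$ and $h\ge h_\kappa$,
$$S\big(\chi(\cdot/h)w\big)\le S(w)+\kappa+C_\kappa\int_{h\le|x|\le2h}|w|^2dx .$$
\end{lemma}

\begin{proof}
The functional $S$ is bounded in terms of the mass. If the claim fails, there are thus $w_n\in\BB_R$ and $h_n\to\infty$ such that the integral tends to $0$ and $S(\chi(\cdot/h_n)w_n)\ge S(w_n)+\kappa$. Let $w_n^-$, $w_n^0$, $w_n^+$ be the restrictions of $w_n$ to $x<-2h_n$, $|x|<h_n$, $x>2h_n$. The free propagator across a gap of length $h_n$ is $\diag(1,e^{2ikh_n})$, which tends to $e_1e_1^T$. Lemma \ref{lem:basic}(1) and (4) therefore give
$$a(w_n)-a(w_n^+)a(w_n^0)a(w_n^-)\to0,\qquad a\big(\chi(\cdot/h_n)w_n\big)-a(w_n^0)\to0,$$
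locally uniformly in $\C_+$. Along a subsequence, Montel's theorem gives $a(w_n^0)\to f$ and $a(w_n)\to fg$, with $f,g$ holomorphic and $fg\not\equiv0$ by Lemma \ref{lem:basic}(4).

For both $w_n$ and $\chi(\cdot/h_n)w_n$, the zeros with $\Imag\nu\ge\delta$ stay in a compact set by Lemma \ref{lem:basic}(4), and the others contribute at most $C\delta^2$ to $S$ by Lemma \ref{lem:basic}(5). By the theorem of Hurwitz, the two values of $S$ converge to the corresponding sums over the zeros of $fg$ and of $f$. The second sum is at most the first, which is a contradiction.
\end{proof}

The next estimate uses no decay at infinity. Its proof borrows the local Galilean change of frame and the average over scales from Dodson and Murphy \cite{DM}. The coercivity, which they obtain below the ground state, comes here from the trace formula.

\begin{proposition}\label{prop:virial}
For all $\kappa,L>0$ there is $Z_0$ with the following property. Let $w(z)=\Phi_zw(0)$ stay in $\BB_R$, and let $Z\ge Z_0$. Then, for every $C^1$ curve $X$,
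\begin{equation}\label{eq:local}
\frac1Z\int_0^Z\int_{|x-X(z)|\le L}\Big(|w|^4+\big|\partial_x|w|\big|^2\Big)dx\,dz\le16\,S(w)+\kappa\Big(1+\frac1Z\int_0^Z|\dot X|\,dz\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:global}
\frac1Z\int_0^Z\|w(z)\|_{L^\infty}^4\,dz\le C\,S(w)+\kappa .
\end{equation}
\end{proposition}

\begin{proof}
The quantity $S(w)$ does not depend on $z$. The densities $\rho=|w|^2$ and $J=\Imag(\bar w\,\partial_xw)$ satisfy
$$\partial_z\rho+2\partial_xJ=0,\qquad \partial_zJ+\partial_x\big(2|\partial_xw|^2-\tfrac12\partial_x^2\rho-\rho^2\big)=0 .$$
Let $h\ge h_0=\max(1,L,h_\kappa)$. We put $\chi_h=\chi((x-X)/h)$, $\phi=\chi_h^2$, $\Psi=\int_X^x\phi$, and
$$m=\int\phi\rho,\quad p=\int\phi J,\quad \zeta=\frac p{m+\kappa^2},\quad e_h=\int_{h\le|x-X|\le2h}\big(|\partial_xw|^2+\rho\big).$$
The function $Y=\int\Psi(J-\zeta\rho)\,dx$ satisfies $|Y|\le C_\kappa h$ and
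$$\dot Y=2\int\phi|\partial_xw|^2-2\zeta p-\int\phi\rho^2-\frac12\int\rho\,\partial_x^2\phi-\dot X(p-\zeta m)-\dot\zeta\int\Psi\rho .$$
Since $|p|\le R\sqrt m$, we have $|p-\zeta m|\le R\kappa$. The two conservation laws give $|\dot m|+|\dot p|\le C(1+|\dot X|)e_h/h$, hence $|\dot\zeta|\le C_\kappa(1+|\dot X|)e_h/h$. Set
$$I_1=\int\phi\,|\partial_xw-i\zeta w|^2,\qquad I_2=\int\phi\rho^2 .$$
As $\zeta^2m\le\zeta p$, we have $I_1\le\int\phi|\partial_xw|^2-\zeta p$, and therefore
$$\tfrac12(I_1+I_2)+\tfrac32(I_1-I_2)=2I_1-I_2\le\dot Y+(1+|\dot X|)(C\kappa+C_\kappa e_h).$$
An integration by parts shows that $I_1-I_2\ge E(e^{-i\zeta x}\chi_hw)-Ce_h$. The factor $e^{-i\zeta x}$ does not change $S$. By Lemmas \ref{lem:basic}(5) and \ref{lem:cut},
$$I_1+I_2\le2\dot Y+16\,S(w)+(1+|\dot X|)(C\kappa+C_\kappa e_h).$$
The left-hand side dominates the inner integral in \eqref{eq:local}. We average over $z\in[0,Z]$ and over the $n$ scales $h=h_0,2h_0,\dots,2^{n-1}h_0$, for which $\sum_he_h\le R^2$. Choosing $n$ large, then $Z$ large, and renaming $\kappa$, we obtain \eqref{eq:local}.

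For \eqref{eq:global}, fix a smooth positive function $g$ with $\int g=1$. For $0<q<M(w)+1$, define the curve $X_q(z)$ by $\int_{-\infty}^{X_q}(\rho+g)\,dx=q$. Then $\dot X_q=2J/(\rho+g)$ at the point $X_q$, so that $\int|\dot X_q|\,dq=2\int|J|\,dx\le C$. On the interval $I$ of length $L$ centered at a maximum of $|w|$,
$$\|w\|_{L^\infty}^2\le M(w)/L+2\|w\|_{L^2(I)}\big\|\partial_x|w|\big\|_{L^2(I)} .$$
The set of $q$ with $X_q\in I$ has measure at least $\|w\|_{L^2(I)}^2$, and thus
$$\|w\|_{L^\infty}^4\le\frac C{L^2}+8\int\int_{|x-X_q|\le L}\big|\partial_x|w|\big|^2dx\,dq .$$
It remains to take $L$ large and to integrate \eqref{eq:local} with respect to $q$.
\end{proof}

\subsection{Decomposition into solitons and radiation}

We recall the Darboux transformation \cite{MS}, which is used in the stability theory of solitons in \cite{MP,KT}. Let $w$ solve the deterministic NLS. Let $\psi\ne0$ solve its Lax pair \eqref{eq:lax} at $k=\mu\in\C_+$, and let $\Pi$ be the orthogonal projector onto $\psi$. Then $w+4\Imag\mu\;\Pi_{12}$ is a solution, and the matrix $D(k)=k-\bar\mu-(\mu-\bar\mu)\Pi$ maps the solutions of the old Lax pair to those of the new one.

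This can be iterated with solutions $\psi_j$ of the Lax pair of $w$ at distinct points $\mu_j$, each $\psi_j$ being transported by the previous matrices $D(\mu_j)$. The result does not depend on the order. It has the form $w+\FF(\mu;\Pi_1,\dots,\Pi_N)$, where $\Pi_j$ projects onto $\psi_j$ and $\FF$ is smooth.

Conversely, let $u$ be a Schwartz function and let $\mu_1,\dots,\mu_N$ be simple zeros of $a(u)$. The transformation along an eigenfunction $\psi$ removes the corresponding zero, and it is undone by the transformation along $(-\bar\psi_2,\bar\psi_1)^T/|\psi|^2$. One obtains a Schwartz solution $w$ and solutions $\psi_j$, unbounded as $x\to+\infty$ and as $x\to-\infty$, such that
\begin{equation}\label{eq:darboux}
\Phi_zu=w(z)+\FF(\mu;\Pi_1,\dots,\Pi_N),\qquad a(u)=a(w)\prod_{j=1}^NB_{\mu_j}.
\end{equation}

\begin{proposition}\label{prop:decomposition}
Let $u\in\BB_R$ with $\Delta=\Delta_t(u)$ small enough. There are a solution $w$ that stays in $\BB_C$, with $S(w)\le C\Delta^4$, and affine functions $X_j(z)$, with $|\dot X_j|\le C$ and $|\dot X_j-\dot X_{j'}|\ge c$ for $j\ne j'$, such that the following holds. Assume that $L\ge C$, that $\|w(z)\|_{L^\infty}\le c$, and that the $X_j(z)$ are at mutual distances at least $3L$. Then $\Phi_zu=\sum_jQ_j+v$, where $Q_j$ is a soliton with eigenvalue $\lambda_j(t)$ and center within distance $C$ of $X_j(z)$, and
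\begin{equation}\label{eq:remainder}
|v|\le C\big(|w|+e^{-c|\cdot|}*|w|\big)+C\big(\Delta+e^{-cL}\big)\sum_je^{-c|x-X_j(z)|}.
\end{equation}
\end{proposition}

\begin{proof}
We apply \eqref{eq:darboux} to the zeros $\mu_j$ of Lemma \ref{lem:zeros}. Then $S(w)\le C\Delta^4$ and $|a(\mu_j;w)|\ge c$. By \eqref{eq:expansion}, $M(w)\le M(u)$ and $|E(w)|\le C$, so $w$ stays in $\BB_C$.

Fix $j$, write $\mu=\mu_j$, and let $r,l$ be associated with $w(z)$ at $k=\mu$. Since $a(\mu;w)\ne0$, there are constants $\alpha,\alpha'$ such that
$$\psi_j=\alpha\,e^{-i(\mu x+2\mu^2z)}\,r+\alpha'\,e^{i(\mu x+2\mu^2z)}\,(-l_2,l_1)^T .$$
Neither constant vanishes, because $\psi_j$ is unbounded at both ends. The two scalar coefficients have the same modulus along a line $x=X_j(z)$ with $\dot X_j=-4\Real\mu$. These velocities are separated by Assumption \ref{ass}.

From $|lr|\ge c$ and $|l|,|r|\le1$, we get $|l|,|r|\ge c$. The equations for the second components give $|r_2|+|l_2|\le C\|w\|_{L^\infty}$. If $\|w\|_{L^\infty}$ is small, the first component of $\psi_j$ therefore dominates at $X_j+C$ and the second dominates at $X_j-C$. At some intermediate point $x_j$, the ratio $m$ of the second component to the first has modulus one. This ratio solves
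\begin{equation}\label{eq:riccati}
\partial_xm=2i\mu m-\bar w-wm^2 .
\end{equation}
For $\|w\|_{L^\infty}<\Imag\mu$, we have $\partial_x|m|<0$ wherever $|m|=1$. Thus $|m|\le1$ for $x\ge x_j$. With $m^0=m(x_j)e^{2i\mu(x-x_j)}$, the Duhamel formula gives $|m-m^0|\le2e^{-c|\cdot|}*|w|$ for $x\ge x_j$. The same argument applies to $1/m$ for $x\le x_j$. If $\Pi_j^0$ projects onto $(1,m^0)^T$, we deduce
$$\big|\Phi_zu-\FF(\mu;\Pi_1^0,\dots,\Pi_N^0)\big|\le|w|+Ce^{-c|\cdot|}*|w| .$$

Consider the interval of points $x$ for which $x_j$ is the nearest of $x_1,\dots,x_N$. There, for $j'\ne j$, the matrix $\Pi_{j'}^0$ is within $Ce^{-c|x-x_{j'}|}$ of a constant diagonal projector. We replace it by this projector and perform the $j$-th transformation last. The other transformations contribute zero to $\FF$, and they multiply $m^0$ by a constant whose modulus is bounded above and below. Hence $\FF$ becomes a soliton with eigenvalue $\mu_j$ and center within distance $C$ of $x_j$. Replacing $\mu_j$ by $\lambda_j(t)$ changes this soliton by at most $C\Delta e^{-c|x-x_j|}$. This proves \eqref{eq:remainder}.
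\end{proof}

\section{Convergence analysis}\label{sec:convergence}

Equation \eqref{eq:main} has a unique global solution $u^\eps$ in $H^1$, and its mass is conserved. This is proved in \cite{dBD10} without mean dispersion, and adding a drift to $W$ does not change the null sets on bounded time intervals. The solution is continuous with values in the Schwartz space. Indeed, the linear group acts continuously on $\{u\in H^n:x^nu\in L^2\}$, and the norm of $|u|^2u$ in this space is at most $C_n\|u\|_{L^\infty}^2$ times that of $u$.

For $L_0>0$, let $d_{t,L_0}(u)$ be the infimum of $\|u-\sum_jQ_j\|_{L^\infty}$ over the solitons $Q_j$ with eigenvalues $\lambda_j(t)$ whose centers are at mutual distances at least $L_0$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $u_0$ satisfy Assumption \ref{ass}, let $u^\eps$ solve \eqref{eq:main}, and let $\lambda_j(t)$ and $a_t^*$ be given by the limit model \eqref{eq:model}. For all $T,L_0>0$,
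$$\sup_{0\le t\le T}\big\|a(u^\eps(t))-a_t^*\big\|_\Sigma\longrightarrow0,\qquad \int_0^Td_{t,L_0}\big(u^\eps(t)\big)^4dt\longrightarrow0$$
in probability as $\eps\to0$.
\end{theorem}

By the first limit and Lemma \ref{lem:zeros}, $N$ eigenvalues of $u^\eps(t)$ converge to the $\lambda_j(t)$ and all the others tend to the real axis, uniformly in $t$. By the second, outside a set of times of vanishing measure, $u^\eps(t)$ is uniformly close on $\R$ to a sum of $N$ separated solitons whose amplitudes follow \eqref{eq:law}.

We write $u=u^\eps$ and, for $R>\|u_0\|_{H^1}$, we set
$$\tau=T\wedge\inf\{t:\|u(t)\|_{H^1}\ge R\}.$$
The notation $o(1)$ refers to $\eps\to0$, all other parameters being fixed.

\subsection{Evolution of the invariants and boundedness of the energy}

The noise contains two derivatives, so the It\^o formula loses regularity. We avoid this with a perturbed test function in the sense of \cite{PSV}, which here gives an exact identity. Put $K_s=e^{-i\eps s\partial_x^2/2}$ and
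$$\RR I(u)=\int_0^\infty e^{-s}I(K_su)\,ds .$$

\begin{lemma}\label{lem:ito}
For $I=E$ and for $I=a(k;\cdot)$ with $k\in\C_+$,
\begin{equation}\label{eq:ito}
d\,\RR I(u)=\tfrac12\NN\RR\NN I(u)\,dt-\RR\NN I(u)\,dW .
\end{equation}
On $\BB_R$ and for $\Imag k\ge\delta$,
\begin{equation}\label{eq:approx}
|\RR a-a|+|\RR\NN a-\NN a|+|\NN\RR\NN a-\NN^2a|\le C_\delta\,\eps^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The functional $\RR I$ is smooth on $H^1$, and $u$ is an It\^o process in this space. Hence $\RR I(u)$ has diffusion coefficient $\DD\RR I$ and drift $(\eps^{-1}(\DD+\NN)+\frac12\DD^2)\RR I$. The operators $\RR$ and $\DD$ commute, and an integration by parts gives $\RR I+\frac\eps2\DD\RR I=I$. Since $\Phi_z$ conserves $I$, we have $\DD I=-\NN I$. Thus $\DD\RR I=-\RR\NN I$, and the drift equals
$$\frac1\eps\big(\DD I+\NN\RR I\big)=\frac1\eps\NN(\RR I-I)=\frac12\NN\RR\NN I .$$
With $F(u)=2i|u|^2u$, we have $\NN I(u)=I'(u)F(u)$ and
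\begin{equation}\label{eq:NRN}
\NN\RR\NN I(u)=\int_0^\infty e^{-s}\,(\NN I)'(K_su)\,K_sF(u)\,ds .
\end{equation}
The map $F$ is bounded on bounded sets of $H^1$, and
\begin{equation}\label{eq:holder}
\|K_sf-f\|_{L^2}+\|K_sf-f\|_{L^\infty}\le C(\eps s)^{1/4}\|f\|_{H^1}.
\end{equation}
By Lemma \ref{lem:basic}(4), $a$ and $\NN a$ have derivatives bounded on bounded sets of $L^2\cap L^\infty$. This gives \eqref{eq:approx}.
\end{proof}

\begin{lemma}\label{lem:average}
Let $G(t,u)$ be bounded and uniformly continuous on $[0,T]\times\BB_{R'}$ for every $R'$, where $\BB_{R'}$ carries the $L^2$ distance. For every $Z>0$,
$$\E\sup_{t\le\tau}\Big|\int_0^t\Big(G(s,u(s))-\frac1Z\int_0^ZG(s,\Phi_zu(s))\,dz\Big)ds\Big|=o(1).$$
\end{lemma}

\begin{proof}
Let $\omega$ be the modulus of continuity of $W$ on $[0,T]$. For $s+\eps Z\le\tau$ and $z\le Z$, we compare the Duhamel formulas for $u(s+\eps z)$ and $\Phi_zu(s)$. Both functions are bounded in $H^1$, and the linear propagators differ by factors $e^{iy\partial_x^2}$ with $|y|\le\omega(\eps Z)$. The Gronwall lemma gives
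$$\|u(s+\eps z)-\Phi_zu(s)\|_{L^2}\le C_Z\,\omega(\eps Z)^{1/2}.$$
We may thus replace $G(s,\Phi_zu(s))$ by $G(s+\eps z,u(s+\eps z))$, and shifting the integral in $s$ costs $O(\eps Z)$. Dominated convergence concludes the proof.
\end{proof}

\begin{proposition}[Boundedness of the energy]\label{prop:energy}
We have $\lim_{R\to\infty}\limsup_{\eps\to0}\PP(\tau<T)=0$.
\end{proposition}

\begin{proof}
In this proof, $C$ does not depend on $R$. By the Gagliardo--Nirenberg inequality and conservation of mass, there is $C$ such that $Y=\RR E(u)+C$ is comparable to $1+\|\partial_xu\|_{L^2}^2$, with $Y\ge1$. The quartic form
$$\NN E(f)=4\int\partial_x|f|^2\,\Imag(\bar f\partial_xf)\,dx$$
satisfies
$$|(\NN E)'(f)g|\le C\big(\|f\|_{L^\infty}^2\|\partial_xf\|_{L^2}\|\partial_xg\|_{L^2}+\|f\|_{L^\infty}\|g\|_{L^\infty}\|\partial_xf\|_{L^2}^2\big).$$
By \eqref{eq:NRN} and \eqref{eq:holder}, we get $|\NN\RR\NN E(u)|\le C\|u\|_{L^\infty}^4Y+o(1)$ on $\BB_R$. The logarithm being concave, \eqref{eq:ito} gives
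$$\E\log Y(\tau)\le C+C\,\E\int_0^\tau\|u(t)\|_{L^\infty}^4dt+o(1).$$
The $L^2$ theory of the deterministic equation \cite{Tsutsumi,Cazenave} bounds $\int_0^1\|\Phi_zf\|_{L^\infty}^4dz$ in terms of $M(f)$ only. Lemma \ref{lem:average}, with $G=\|u\|_{L^\infty}^4$ and $Z=1$, then yields $\E\log Y(\tau)\le C+o(1)$. On the event $\tau<T$, we have $\log Y(\tau)\ge2\log R-C$, and the result follows from the Markov inequality.
\end{proof}

\subsection{Local error}

We measure the defect of the limit model by
$$G(t,u)=\|\NN a(u)\|_\Sigma^4+\big\|\tfrac12\NN^2a(u)-\partial_ta_t^*\big\|_\Sigma^4+d_{t,L_0}(u)^4 .$$

\begin{proposition}[Averaged defect]\label{prop:defect}
There is $C$ with the following property. For all $\kappa,L_0>0$ there is $Z$ such that, for all $t\in[0,T]$ and $u\in\BB_R$,
$$\frac1Z\int_0^ZG(t,\Phi_zu)\,dz\le C\,\Delta_t(u)^4+\kappa .$$
\end{proposition}

\begin{proof}
By \eqref{eq:bounded}, $G(t,\Phi_zu)\le C$. We may therefore assume that $\Delta=\Delta_t(u)$ is small, and take $w$ and $X_j$ from Proposition \ref{prop:decomposition}. Let $L\ge L_0$ be large. The set of $z$ for which two of the $X_j(z)$ are closer than $3L$ has measure at most $CL$.

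Let $z$ lie outside this set. If $\|w(z)\|_{L^\infty}\le c$, then Proposition \ref{prop:emission}, estimate \eqref{eq:remainder} and Young's inequality give
$$G(t,\Phi_zu)\le C\Big(\Delta^4+\|w(z)\|_{L^\infty}^4+\sum_j\int_{|x-X_j(z)|\le3L}|w(z)|^4dx+\frac1L\Big).$$
If $\|w(z)\|_{L^\infty}>c$, the same inequality holds because $G\le C$. We average in $z$ and use Proposition \ref{prop:virial} with the tolerance $1/L$. For $Z$ large enough in terms of $L$, the average is at most
$$C\Big(\Delta^4+S(w)+\frac1L+\frac LZ\Big),$$
with $C$ independent of $L$. Since $S(w)\le C\Delta^4$, it remains to choose $L$ and then $Z$.
\end{proof}

\subsection{Global error}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $R$, $L_0$ and $\kappa>0$. For $u\in\BB_R$, the function $f=a(u)-a_t^*$ satisfies $|f|_\infty+|f|_2\le C$, and $|f(k)|\le C_\delta/|k|$ for $\Imag k\ge\delta$, by Lemma \ref{lem:basic}. There is thus a compact set $\KK\subset\Sigma$, independent of $t$ and $u$, such that
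$$\Delta_t(u)^4\le\int_\KK|f(k)|^4\Imag k\,d^2k+\kappa .$$
Let $G_\KK\le G$ be defined like $G$, with integrals over $\KK$ in place of $\Sigma$. By Lemma \ref{lem:basic}(4) and the inequality $\|v\|_{L^\infty}^2\le\|v\|_{L^2}\|\partial_xv\|_{L^2}$, it satisfies the assumptions of Lemma \ref{lem:average}.

Since $a(u_0)=a_0^*$, Lemma \ref{lem:ito} gives, for $k\in\KK$ and $t\le\tau$,
$$a(u(t))-a_t^*=\int_0^t\Big(\tfrac12\NN^2a(u(s))-\partial_sa_s^*\Big)ds-\int_0^t\NN a(u(s))\,dW(s)+\varrho(t),$$
where $\E\sup_{t\le\tau}|\varrho(t)|^4=o(1)$ uniformly on $\KK$. Define
$$y(t)=\E\sup_{s\le t\wedge\tau}\Delta_s(u(s))^4 .$$
We apply the Burkholder--Davis--Gundy and H\"older inequalities for each $k$ and integrate over $\KK$. This yields
$$y(t)\le C\,\E\int_0^{t\wedge\tau}G_\KK(s,u(s))\,ds+\kappa+o(1).$$
On the other hand, Lemma \ref{lem:average} and Proposition \ref{prop:defect} give
$$\E\int_0^{t\wedge\tau}G_\KK(s,u(s))\,ds\le C\int_0^ty(s)\,ds+T\kappa+o(1).$$
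The terms $o(1)$ are uniform in $t$, and $C$ does not depend on $\kappa$. By the Gronwall lemma,
$$\limsup_{\eps\to0}\Big(y(T)+\E\int_0^\tau d_{t,L_0}(u(t))^4dt\Big)\le C\kappa .$$
As $\kappa$ is arbitrary, the limit is zero for every $R$. Proposition \ref{prop:energy} allows us to replace $\tau$ by $T$ in the convergence in probability.
\end{proof}

\section{Application to pulse broadening}\label{sec:application}

Theorem \ref{thm:main} determines two quantities that are measured at the end of a fiber, the peak amplitude and the power spectrum. We write $\hat u(p)=\int e^{-ipx}u(x)\,dx$.

\begin{corollary}\label{cor:spectrum}
Under Assumption \ref{ass}, the following limits hold in measure with respect to $\PP\otimes dt$ on every bounded time interval. The peak amplitude $\|u^\eps(t)\|_{L^\infty}$ tends to $\max_j2\eta_j(t)$, or to $0$ if $N=0$. For every $\varphi\in C_c(\R)$,
$$\int\varphi(s)\,|\hat u^\eps(t,-2s)|^2ds\longrightarrow\int\varphi(s)\Big(\sum_{j=1}^N\pi^2\sech^2\frac{\pi(s-\xi_j)}{2\eta_j(t)}+n_t(s)\Big)ds .$$
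\end{corollary}

\begin{proof}
The first limit follows from Theorem \ref{thm:main} by taking $L_0$ large. For the second, by Theorem \ref{thm:main} and Proposition \ref{prop:energy}, it suffices to treat, for fixed $t$, a deterministic sequence $u=\sum_jQ_j+v\in\BB_R$ along which $\Delta_t(u)\to0$, $\|v\|_{L^\infty}\to0$, and the distances between the centers tend to infinity. The cross terms then vanish in the limit, and the solitons give the sum over $j$.

Proposition \ref{prop:emission}, with $L$ tending to infinity slowly, shows that $a(v)\to a_t^*/\prod_jB_{\lambda_j(t)}$ locally uniformly in $\C_+$. For fixed $k$, the ratio $m=r_2/r_1$ associated with $v$ solves \eqref{eq:riccati}, with $k,v$ in place of $\mu,w$. It satisfies $|m|\le1$ once $\|v\|_{L^\infty}<\Imag k$, and then $\|m\|_{L^q}\le C_k\|v\|_{L^q}$ for $q=2,\infty$. The term $vm^2$ therefore tends to $0$ in $L^2$, and
$$\log a(k;v)=\int vm\,dx=-\frac1{2\pi i}\int\frac{|\hat v(-2s)|^2}{s-k}\,ds+o(1).$$
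Taking real parts, we see that the Poisson integrals of the bounded measures $|\hat v(-2s)|^2ds$ converge to that of $n_t(s)\,ds$. This implies their vague convergence.
\end{proof}

For example, let $u_0=\alpha\sech x$ with $\frac12<\alpha<\frac32$. Then $a(u_0)$ has the single zero $i(\alpha-\frac12)$ and no real zero \cite{SY}. The pulse forms a soliton of amplitude $A=2\alpha-1$, whose width doubles at the distance $z=225/(32A^4\eps)$ to leading order. For large $t$, every soliton of the limit model has amplitude equivalent to $(32t/15)^{-1/4}$, whatever its initial size, and its mass tends to zero.

\begin{remark}
The theorem concerns bounded intervals of $t$ and gives no rate in $\eps$. The eigenvalues are controlled at all times, but the profile only on average in time. Solitons with equal velocities are excluded, since they need not separate. The nonzero mean dispersion is essential, so our result says nothing about the blow-up conjecture for higher powers with zero mean dispersion discussed in \cite{BdBD,LV}.
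\end{remark}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
(1) The matrix $U_v$ is skew-Hermitian and $\Lambda+\Lambda^*\le0$, so $\TT[U_v]$ is a contraction. The Gronwall lemma gives the first bound. For the second, by density and Fatou's lemma, we may take $v\in C_c^\infty((y,x))$. The function $\TT(x,y)-e^{(x-y)\Lambda}$ is then entire in $k$ and is $O(1/|k|)$ for $\Imag k\ge0$. It belongs to the Hardy space, so its norm $|\cdot|_2$ is attained on $\R$. For real $k$, the matrix $e^{-(x-y)\Lambda}\TT(x,y)$ lies in $SU(2)$ and has diagonal entries $a,\bar a$. In the Hilbert--Schmidt norm, we obtain
$$\int_\R\big|\TT(x,y)-e^{(x-y)\Lambda}\big|^2dk=4\Real\int_\R(1-a)\,dk=2\pi M(v),$$
by closing the contour and using \eqref{eq:expansion}.

(2) Let $\TT^0,r^0$ correspond to $U_v$. Then
\begin{align*}
r(x)-e_1&=r^0(x)-e_1+\int_{-\infty}^xe^{(x-y)\Lambda}P(y)e_1\,dy+\int_{-\infty}^x\big(\TT^0(x,y)-e^{(x-y)\Lambda}\big)P(y)e_1\,dy\\
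&\quad+\int_{-\infty}^x\TT^0(x,y)P(y)\big(r(y)-e_1\big)dy .
\end{align*}
We bound $r^0-e_1$ and the second integral by (1). The first integral is bounded by the Plancherel theorem, since $Pe_1$ is a multiple of $e_2$. The Gronwall lemma and the Minkowski inequality handle the last term. The proof for $l$ is the same.

(3) Differentiating $l[U]\,r[U']$ in $x$ gives $a[U]-a[U']=\int l[U]\,(U-U')\,r[U']\,dx$. As $U-U'$ is off-diagonal, the integrand is at most $C|U-U'|(|l_2[U]|+|r_2[U']|)$, and we apply (1) and (2).

(4) Iterating the equation for $r$ gives
$$a(k;u)=1+\sum_{n\ge1}(-1)^n\int_{x_1>y_1>\dots>x_n>y_n}\prod_{j=1}^nu(x_j)\bar u(y_j)e^{2ik(x_j-y_j)}\,dx\,dy .$$
The $n$-th term is at most $(M(u)/2\delta)^n/n!$, and a similar bound holds when $u$ and $\bar u$ are treated as independent variables. The series thus defines an entire function on $L^2\times L^2$, bounded on bounded sets, and the Cauchy estimates apply. For $u\in\BB_R$, the function $\bar ur_1$ is bounded in $H^1$, since $|r_1|\le1$ and $|\partial_xr_1|\le|u|$. Taking the Fourier transform of $\partial_xr_2=2ikr_2-\bar ur_1$, we get
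$$\|r_2\|_{L^2(dx)}\le C\sup_{p\in\R}\frac1{|p-2k|(1+|p|)}\le\frac{C_\delta}{|k|},$$
and we conclude with $a-1=\int ur_2\,dx$.

(5) Since $|a|\le1$, we have $|a(iy)|\le\prod|B_\nu(iy)|$ for any finite set of zeros. Letting $y\to\infty$ and using \eqref{eq:expansion} gives the first inequality. For $u\in C_c^\infty$, the coefficient of $k^{-3}$ in the logarithm of \eqref{eq:factor} gives the trace formula
$$E(u)=16\sum_\nu(\Real\nu)^2\Imag\nu-\frac{16}3S(u)-\frac4\pi\int_\R s^2\log|a(s;u)|^2ds,$$
whose first and last terms are nonnegative.
\end{proof}

\end{document}
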